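\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[boxed,linesnumbered,noend]{algorithm2e}
\usepackage{enumitem}
\setlist{nosep}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\OPTph}{\mathrm{OPT}_{\mathrm{ph}}}

\title{Nearly Tight Deterministic Bounds for\\ Non-Clairvoyant Weighted and Unweighted Flow Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online scheduling on a single machine to minimize weighted flow time, when the processing time of a job is revealed only by its completion. Motwani, Phillips and Torng (SODA 1993) proved that deterministic algorithms have competitive ratio $\Omega(n^{1/3})$ on $n$ jobs, even with unit weights, and the correct ratio has remained open. We determine it up to polylogarithmic factors, with and without weights. For arbitrary weights we give an $O(\sqrt n\log^4 n)$-competitive algorithm, and show that none is $o(\sqrt{n/\log n})$-competitive. For unit weights the optimal exponent is irrational: we give an $O(n^{\sqrt2-1}\log^4 n)$-competitive algorithm, and show that none is $o(n^{\sqrt2-1})$-competitive. Our algorithms run at unit speed, and know neither $n$ nor the range of the weights.
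\end{abstract}

\section{Introduction}

Jobs arrive over time at a single machine, which may preempt them freely. The flow time of a job is the time from its release to its completion, and the goal is to minimize the weighted sum of the flow times. When processing times are revealed upon release, the unweighted problem can be solved optimally online \cite{Sch68}. For the weighted problem, Azar and Touitou \cite{AT18} gave a deterministic $O(\log\min(P,D,W))$-competitive algorithm, where $P$, $D$ and $W$ are the largest ratios between processing times, densities and weights. Their algorithm is not told these parameters, but it does need the processing time of every job.

An algorithm that learns a processing time only by completing the job is called \emph{non-clairvoyant}. Motwani, Phillips and Torng \cite{MPT94} introduced this model. For $n$ jobs of unit weight they proved lower bounds of $\Omega(\log n)$ for randomized algorithms and $\Omega(n^{1/3})$ for deterministic algorithms. The randomized bound was matched in \cite{BL04}. The deterministic bound was not, as recently pointed out in \cite{LSSS26}. We are not aware of any published deterministic algorithm with ratio $O(n^{1-\epsilon})$, even for unit weights.

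\subsection*{Our Results}

We find the optimal exponent for deterministic non-clairvoyant algorithms in both versions of the problem.
\begin{itemize}
\item For weighted flow time, there is an $O(\sqrt n\log^4 n)$-competitive algorithm, and there is no $o(\sqrt{n/\log n})$-competitive algorithm.
\item For unweighted flow time, there is an $O(n^{\sqrt2-1}\log^4 n)$-competitive algorithm, and there is no $o(n^{\sqrt2-1})$-competitive algorithm. Here $\sqrt2-1\approx0.414$.
\end{itemize}
The upper bounds are Theorem \ref{thm:upper} and the lower bounds are Theorem \ref{thm:lower}. In particular, weights make the problem polynomially harder.

All results are for the usual online model, in which $n$ is not announced. The lower bounds use this: they compare the behavior of one algorithm on inputs of two different lengths, and show that its ratio is large for infinitely many $n$. We do not determine the logarithmic factors.

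\subsection*{Related Work}

For clairvoyant weighted flow time, the result of \cite{AT18} followed an $O(\log^2P)$ bound by Chekuri, Khanna and Zhu \cite{CKZ01} and an $O(\log W)$ bound by Bansal and Dhamdhere \cite{BD07}. A constant ratio was ruled out by Bansal and Chan \cite{BC09} for deterministic algorithms, and by Lindermayr \cite{Lin26} for randomized algorithms.

For non-clairvoyant unweighted flow time, Kalyanasundaram and Pruhs \cite{KP03} introduced a randomized multilevel feedback algorithm, and Becchetti and Leonardi \cite{BL04} obtained the optimal ratio $O(\log n)$ with it. Deterministic guarantees have been obtained by giving the algorithm more power. With speed $1+\epsilon$, constant ratios are possible without weights \cite{KP00} and with weights \cite{BD07}. Other models supply estimates of the processing times \cite{ALT21}, or reveal a processing time when a fixed fraction of the job remains \cite{GKLSY25}. For non-preemptive flow time, Geng, Sun, Yang and Zhang \cite{GSYZ25} showed that not knowing $n$ can cost a polynomial factor.

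\subsection*{Our Technique}

\textbf{Lower bounds.} We start from the method of \cite{MPT94}. Suppose that the algorithm holds almost finished jobs of total weight $K$ and total remaining volume $\lambda$, while the optimum holds one job of weight $1$ and has paid $C$ so far. A stream of $KC/\lambda$ tiny jobs then forces a ratio of $\Omega(K)$. Releasing $K$ jobs together, as in \cite{MPT94}, reaches this state with $C/\lambda=K^2$.

We release the jobs in slowly growing batches instead. An algorithm that is $a$-competitive on this short prefix cannot spend long on the newest batch, because the older batches weigh much more. This lets us reach the same state with $C/\lambda=O(aK)$. With unit weights and ratio $n^\alpha$ we have $a\approx K^\alpha$, which yields $\alpha(2+\alpha)\ge1$. With weights, each batch can be a single job, so $a$ is only logarithmic in $K$.

\textbf{Algorithm.} Both upper bounds come from one algorithm with a parameter $\gamma\in\{1,\sqrt2\}$. It keeps an estimate $\Gamma$ of the optimum and, like multilevel feedback, moves the jobs through a sequence of bins. The capacities of the bins decrease geometrically. A bin of capacity about $K$ first leaves the machine to older jobs for time about $\Gamma/K^\gamma$. It then runs weighted round robin on its own jobs, and finally promotes them all to the next bin. Since a bin is always emptied completely, the delay it has suffered is not passed on to its next jobs.

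A bin promotes when half of its weight has received a large amount of processing, or earlier if it is light. Early promotions keep old jobs from starving, but they could flood the next bin. To control them we use hindsight. If old jobs absorb much processing now, then the optimum must have held a large weight in the past. This follows from a comparison of volumes, as is common in flow time analysis \cite{LR97,BD07,AT18}. Periods for which we have such evidence pay for geometrically growing waits between early promotions. The main lemma shows that a bin can then overflow only if $\Gamma$ is smaller than the optimum.

\section{Preliminaries}

\subsection{The Model}

An instance consists of $n$ jobs. A job $J$ has a release time $r(J)\ge0$, a weight $w(J)>0$ and a processing time $p(J)\ge1$. Our algorithm uses the normalization $p(J)\ge1$ only for its first estimate of the optimum. The machine has unit speed, and it may be shared among jobs or left idle. If $J$ completes at time $c(J)$, the cost of the schedule is $\sum_Jw(J)(c(J)-r(J))$.

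The algorithm learns $w(J)$ at time $r(J)$, and learns $p(J)$ only when $J$ completes. It is not given $n$. It is \emph{$f(n)$-competitive} if, for every $n$ and every instance with at most $n$ jobs, its cost is at most $f(n)\cdot\OPT$, where $\OPT$ is the optimal offline cost. Logarithms are to base $2$.

\subsection{Common Definitions}

\begin{defn}
A job is \emph{alive} from its release until its completion.
\begin{itemize}
\item For a set of jobs $S$, let $w(S)$ be its total weight.
\item Let $e_t(J)$ be the processing that the algorithm has given to $J$ by time $t$.
\item Let $W(t)$ and $W^*(t)$ be the alive weight at time $t$ in the algorithm and in a fixed optimal schedule, respectively.
\end{itemize}
\end{defn}

\begin{obs}\label{obs:basic}
The cost of the algorithm is $\int W(t)\,dt$, and $\OPT=\int W^*(t)\,dt$. Moreover, $\OPT\ge\sum_Jw(J)p(J)\ge\sum_Jw(J)e_t(J)$ for every $t$.
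\end{obs}

\section{The $O(n^{1/(1+\gamma)}\log^4n)$-Competitive Algorithm}

Let $\gamma=1$ for arbitrary weights, and $\gamma=\sqrt2$ when all weights equal $1$. The algorithm runs in \emph{phases}, the first of which starts at the first release. It keeps two integers $q$ and $L$, initially $0$ and $1$, which change only between phases. They determine
\[
k=2^L\qquad\text{and}\qquad\Gamma=16^q\,w(J_1),
\]
where $J_1$ is a job released first. Here $k$ is roughly the ratio that the algorithm aims for, and $\Gamma$ is its estimate of $\OPT$.

Alive jobs are kept in bins $A_i$, $i\in\mathbb Z$, and $w(A_i)$ denotes the current weight in $A_i$. A \emph{promotion} of $A_i$ moves all its jobs to $A_{i+1}$. We call the moved set a \emph{group}; it may be empty.

\begin{defn}
The parameters of $A_i$ in a phase are the following.
\begin{itemize}
\item The weight scales are $K_i=2^{q-i}$ and $\theta_i=K_i/k$.
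\item The time scale $\tau_i$ is $\Gamma/K_i^\gamma$, rounded down to an integral power of $2$.
\item With $\delta_i=\max(1,K_i^{2\gamma-2}/k)$, we set
\[
x_i=\frac{\delta_i\tau_i}{\theta_i},\qquad B_i=\frac{K_i}{\delta_i},\qquad d_i=\lceil256L\delta_i\rceil .
\]
\end{itemize}
The bin is \emph{trivial} as long as the jobs released since time $0$ have total weight at most $K_i$, and each of them has weight at most $\theta_i$.
\end{defn}

For $\gamma=1$ we always have $\delta_i=1$.

\begin{defn}
The \emph{progress} of a job $J$ in $A_i$ is the processing it has received in this bin during this phase, divided by $w(J)$. An alive job with progress $x_i$ is \emph{saturated}. Let $\sigma_i$ and $u_i$ be the weights of the saturated and the unsaturated jobs in $A_i$. \emph{Serving} $A_i$ means processing each unsaturated job $J$ in it at rate $w(J)/u_i$.
\end{defn}

\begin{defn}
At any time a bin is either \emph{passive} or \emph{active}.
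\begin{itemize}
\item The promotions of $A_i$ divide the phase into \emph{epochs} of $A_i$. The bin starts each epoch passive.
\item The \emph{clock} of $A_i$ runs whenever all bins of lower index are passive. The \emph{length} of an epoch of $A_i$ is the time measured by this clock during the epoch.
\item An epoch of $A_{i-1}$ is also called a \emph{slot} of $A_i$. Thus jobs enter $A_i$ only between its slots.
\end{itemize}
\end{defn}

The last definition describes the use of hindsight.

\begin{defn}\label{def:confirmed}
Number the epochs of $A_{i-1}$ in the phase consecutively, and view them also as slots of $A_i$.
\begin{itemize}
\item Epoch $j$ is \emph{confirmed} if, during slots $j+1,\dots,j+d_i$, the bin $A_i$ gives at least $16L\delta_i\tau_i$ processing to jobs that it already held at the start of slot $j$.
\item The \emph{quota} of epoch $j$ is $1/d_i$ times the total length of the longest run of consecutive confirmed epochs that ends with epoch $j-d_i-1$. It is $0$ if there is no such run.
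\end{itemize}
\end{defn}

The quota of an epoch is known when the epoch starts. The rules of a phase are given in Algorithm \ref{alg:main}, where $\kappa\ge1$ is an absolute constant fixed in Lemma \ref{lem:overflow}.

\begin{algorithm}[ht]
\caption{\label{alg:main}One phase}
\DontPrintSemicolon
\textbf{At the start:} keep every job in its bin, with progress $0$, and start a new epoch in every bin.\;
\textbf{At any time:}\;
\Indp
Serve the active bin of lowest index. If there is none, stay idle.\;
If an active bin $A_i$ has $u_i\le\sigma_i$, promote it (a \emph{regular} promotion). This takes precedence over the other two kinds of promotion.\;
\Indm
\textbf{Right after each promotion of $A_{i-1}$:}\;
\Indp
If $A_i$ is passive and its current epoch has length at least $\tau_i$, make it active.\;
If $A_i$ is active and trivial, promote it (a \emph{free} promotion).\;
If $A_i$ is still active, $w(A_i)\le B_i$, and the length of its current epoch is at least its quota, promote it as soon as the progress of its unsaturated jobs has grown by $x_i/(8k)$ (an \emph{early} promotion).\;
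\Indm
\textbf{End the phase in the following events:}\;
\Indp
(E1) A promotion would raise some $w(A_i)$ above $\kappa L^3K_i$. Cancel it and increment $q$.\;
(E2) The sum $\sum_Jw(J)e_t(J)$ over all jobs reaches $\Gamma$. Increment $q$.\;
(E3) A release would raise the total number of jobs above $k^{1+\gamma}$. Increment $L$ first.\;
\Indm
\end{algorithm}

It remains to describe the low end of the sequence of bins. In any phase, all sufficiently low bins are trivial throughout. Each such $A_i$ promotes at the multiples of $\tau_i$, counted from the start of the phase. This agrees with the rules, because the $\tau_i$ are powers of $2$. A new job enters below all bins: for every sufficiently low $i$, it moves into $A_{i+1}$ at the first multiple of $\tau_i$ after its release. These conventions do not depend on future jobs. A job released exactly when a phase ends enters in the next phase, and other simultaneous events are handled in any fixed order.

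\section{Analysis of the $O(n^{1/(1+\gamma)}\log^4n)$-Competitive Algorithm}

\begin{thm}\label{thm:upper}
With $\gamma=1$, the algorithm is $O(\sqrt n\log^4n)$-competitive for arbitrary weights. With $\gamma=\sqrt2$, it is $O(n^{\sqrt2-1}\log^4n)$-competitive for unit weights.
\end{thm}

Lemmas \ref{lem:volume}, \ref{lem:delay} and \ref{lem:served} bound the cost of a phase. Lemmas \ref{lem:groups} and \ref{lem:overflow} show that event (E1) occurs only when $\Gamma<\OPT$. Until the proof of the theorem at the end of the section, all hidden constants are independent of $\kappa$.

\begin{obs}\label{obs:param}
The parameters satisfy the following.
\begin{enumerate}[label=(\alph*)]
\item $\tau_{i+1}/\tau_i\in\{2,4\}$, $\;2\le x_{i+1}/x_i\le8$, and $B_{i-1}\le2B_i\le2K_i$.
\item $\tau_i\le x_i\theta_i$, $\;x_i=k\tau_i/B_i$, $\;x_i\ge\Gamma/(2K_i^2)$, and $K_i^3x_i\tau_i\ge\Gamma^2/4$.
\item Incrementing $q$ multiplies $\tau_i$ by $4$ or $8$, and multiplies $x_i$ by at least $2$. Incrementing $L$ leaves $\tau_i$ unchanged and does not decrease $x_i$.
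\item A trivial bin is never served. With unit weights, a bin that is not trivial has $K_i<k^{1+\gamma}$.
\end{enumerate}
\end{obs}

These follow from the definitions. For the last two inequalities in (b), use $\tau_i\ge\Gamma/(2K_i^\gamma)$ and $k\delta_i=\max(k,K_i^{2\gamma-2})\ge K_i^{\gamma-1}$.

\begin{obs}\label{obs:slots}
On the clock of $A_i$, the passive part of an epoch takes at most $2\tau_i$, a slot takes at most $\tau_i$, and a complete slot takes at least $\tau_i/4$.
\end{obs}

\begin{proof}
We use induction on $i$; the claims are clear for the low trivial bins. During a slot, the clock of $A_i$ measures exactly the passive part of the corresponding epoch of $A_{i-1}$. This is at most $2\tau_{i-1}\le\tau_i$, and at least $\tau_{i-1}\ge\tau_i/4$ if the slot is complete. The bin $A_i$ becomes active at the first slot boundary at which its epoch has length at least $\tau_i$, and that length is then at most $2\tau_i$.
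\end{proof}

Fix a phase. If it is the last phase, cut it off at an arbitrary finite time.

\begin{defn}
For this phase, define the following.
\begin{itemize}
\item $\OPTph$ is the integral of $W^*(t)$ over the phase.
\item $\Pi_i$ is the total time in the phase at which $W^*(t)\ge\theta_i$.
\item $T_i$ is the total time for which $A_i$ is served.
\item $M_i$ is the total weight of the jobs that start the phase in $A_i$ or are promoted into it.
\item $F_i(t)$ is the processing that $A_i$ gives, from time $t$ to the end of the phase, to the jobs that it holds at time $t$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:volume}
For every bin $A_i$ and time $t$ in the phase, $F_i(t)\le8Lx_i\,(W^*(t)+\theta_i)$.
\end{lem}

\begin{proof}
For this proof, imagine that completed jobs stay in their bins and take part in promotions. A job never overtakes a job released before it, and two jobs that share a bin stay together forever. We may assume that $A_i$ is nonempty at time $t$. Let $J_0$ be its earliest released job, let $s=r(J_0)$, and let $S$ be the set of jobs released in $[s,t]$. During $(s,t]$, the jobs of $S$ are in the bin of $J_0$ or below it, and all older jobs are strictly above it.

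An active bin always has an unsaturated job. Hence, whenever the machine is not working on $S$ during $(s,t]$, the bin of $J_0$ is passive and its clock runs. By Observation \ref{obs:slots}, in any one phase this takes time at most $\sum_{\ell\le i}2\tau_\ell\le4\tau_i$, with the parameters of that phase. At most $L$ phases so far share a value of $q$. By Observation \ref{obs:param}(c), the total over all phases is at most $8L\tau_i$.

For $J\in S$, let $y(J)$ be $e_t(J)$ plus the contribution of $J$ to $F_i(t)$. We have shown that
\[
\sum_{J\in S}y(J)\ge(t-s)-8L\tau_i+F_i(t).
\]
All this processing takes place in bins of index at most $i$. In one phase these bins give $J$ at most $w(J)\sum_{\ell\le i}x_\ell\le2x_iw(J)$. Summing over phases as before gives $y(J)\le4Lx_iw(J)$.

We also have $y(J)\le p(J)$. The jobs of $S$ that the optimum completes by time $t$ therefore contribute at most $t-s$ to the sum. The others contribute at most $4Lx_iW^*(t)$. Thus $F_i(t)\le4Lx_iW^*(t)+8L\tau_i$, and $\tau_i\le x_i\theta_i$ gives the lemma.
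\end{proof}

\begin{cor}\label{cor:confirmed}
The confirmed slots of $A_i$ have total duration at most $\Pi_i$. In particular, their total length as epochs of $A_{i-1}$ is at most $\Pi_i$.
\end{cor}

\begin{proof}
Throughout a confirmed slot, $F_i(t)\ge16L\delta_i\tau_i=16Lx_i\theta_i$, and so $W^*(t)\ge\theta_i$.
\end{proof}

The next lemma will bound the cost of jobs that wait in passive bins.

\begin{lem}\label{lem:delay}
$\sum_i\tau_iM_i\le288\,k\Gamma$.
\end{lem}

\begin{proof}
We use induction over the phases. Incrementing $q$ multiplies each $\tau_i$ by at most $8$ and $k\Gamma$ by $16$. Incrementing $L$ preserves each $\tau_i$ and doubles $k\Gamma$. In both cases the initial contents of the bins contribute at most $144k\Gamma$. In the first phase they contribute nothing.

Let $e(J)$ be the total processing of $J$ by the end of the phase. Say that $J$ \emph{qualifies} for index $i$ if $w(J)\le\theta_i$ or $e(J)\ge w(J)x_i/(8k)$. In a free or early promotion of $A_i$, all jobs qualify for $i$. In a regular promotion the saturated jobs qualify, and they have at least half the weight.

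We claim that a job that qualifies for $i$ satisfies
\[
w(J)\tau_i\le\Gamma/k^\gamma+8k\,w(J)e(J).
\]
If $w(J)\le\theta_i$, then $K_i\ge kw(J)$, so $w(J)\tau_i\le\Gamma w(J)^{1-\gamma}/k^\gamma$. This equals $\Gamma/k^\gamma$, since $\gamma=1$ or $w(J)=1$. Otherwise $e(J)\ge\theta_ix_i/(8k)\ge\tau_i/(8k)$, and the claim follows again.

By Observation \ref{obs:param}(a), the sum of $w(J)\tau_{i+1}$ over all indices for which $J$ qualifies is at most $8$ times this bound. There are at most $k^{1+\gamma}$ jobs by (E3), and $\sum_Jw(J)e(J)\le\Gamma$ by (E2). Hence promotions contribute at most $2\cdot8\cdot(k\Gamma+8k\Gamma)=144k\Gamma$.
\end{proof}

\begin{lem}\label{lem:served}
$\sum_i\theta_iT_i=O(\OPTph+L\Gamma)$.
\end{lem}

\begin{proof}
The bin $A_i$ can be served in a slot only if it is active after the rules have been applied at the start of that slot. At that moment, one of three cases holds.

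\textbf{Case 1: The bin starts an early promotion.} It promotes after being served for at most
\[
w(A_i)\frac{x_i}{8k}=w(A_i)\frac{\tau_i}{8B_i}\le\frac{\tau_i}8 .
\]
Unless the phase ends first, this happens within the slot, by Observation \ref{obs:slots}. Each job is therefore present in at most one such slot of $A_i$. These slots contribute at most $\tau_iM_i/B_i$ to $T_i$.

\textbf{Case 2: $w(A_i)>B_i$.} Let $S$ be the set of jobs in the bin, and consider the window formed by this slot and the next $d_i$ slots. Say that a job \emph{leaves} when it completes, when it is promoted, or when the phase ends. Call the slot \emph{stable} if, during the window, less than $B_i/8$ weight enters $A_i$ and less than $B_i/8$ weight of $S$ leaves. Each job enters and leaves at most once, so there are $O(d_iM_i/B_i)$ unstable slots. Each contributes at most $\tau_i$ to $T_i$.

If the slot is stable, then $A_i$ stays active throughout the window. Since $u_i>\sigma_i$, we have $u_i>7B_i/16$, while the jobs outside $S$ weigh less than $B_i/8$. Thus $S$ receives at least half the processing given by $A_i$. Over the last $d_i$ slots of the window, this is at least $d_i\tau_i/8\ge16L\delta_i\tau_i$. So stable slots are confirmed, and they contribute at most $\Pi_i\le\Pi_{i+1}$ in total.

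\textbf{Case 3: The length of the current epoch is below its quota.} Consider one epoch of $A_i$, with quota $Q$. Each slot of this kind starts when the length of the epoch is in $[\tau_i,Q)$, and adds at most $\tau_i$ to it. Together these slots contribute at most $Q$.

By Corollary \ref{cor:confirmed}, the confirmed epochs of $A_i$ contribute at most $\Pi_{i+1}$ in total. Suppose that epoch $j$ is unconfirmed and has a positive quota. The maximal run of confirmed epochs containing epoch $j-d_{i+1}-1$ then ends before $j$. The quota of $j$ is at most $1/d_{i+1}$ times the total length of this run, and we charge it to the run. Each run is charged at most $d_{i+1}+1$ times, so unconfirmed epochs contribute at most $2\Pi_{i+1}$.

\smallskip
The three cases give $T_i=O(\Pi_{i+1}+d_i\tau_iM_i/B_i)$. The $\theta_i$ form a geometric sequence, so $\sum_i\theta_i\Pi_{i+1}\le4\,\OPTph$. Substituting the values of $d_i$ and $B_i$, we obtain
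\[
\sum_i\theta_iT_i=O(\OPTph)+O(L/k)\sum_{i:\,T_i>0}\delta_i^2\tau_iM_i .
\]
It suffices to show that the last sum is $O(k\Gamma)$. For the terms with $\delta_i=1$, this is Lemma \ref{lem:delay}.

Terms with $\delta_i>1$ occur only when $\gamma=\sqrt2$ and all weights are $1$. Let $N=k^{1+\gamma}$. Then $M_i\le N$, and $T_i>0$ implies $K_i<N$ by Observation \ref{obs:param}(d). Since $3\gamma-4>0$, these terms add up to at most
\[
\frac{\Gamma N}{k^2}\sum_{i:\,K_i<N}K_i^{3\gamma-4}
=O\Bigl(\frac{\Gamma N^{3\gamma-3}}{k^2}\Bigr)
=O\bigl(\Gamma k^{3(\gamma^2-1)-2}\bigr)=O(k\Gamma).
\]
The last step uses $\gamma^2=2$.
\end{proof}

We turn to overflows. The first step is to show that large regular groups are expensive for the optimum.

\begin{lem}\label{lem:groups}
Suppose that $\OPT\le\Gamma$. Let $\sigma^{(j)}$ be the saturated weight in $A_i$ at the end of its $j$-th epoch, including the last, incomplete epoch. Then
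\[
\sum_j(\sigma^{(j)})^2=O(L^2\Gamma/x_i).
\]
In particular, $\sigma^{(j)}=O(LK_i)$ for every $j$.
\end{lem}

\begin{proof}
Let $J$ become saturated in epoch $j$, and let $\sigma(J)$ be the weight of the jobs that become saturated in this epoch no later than $J$. All unsaturated jobs progress at the same rate. So all these jobs are already in the bin whenever $J$ has positive progress. While $J$ is being processed we therefore have $u_i>w(A_i)/2\ge\sigma(J)/2$, and its progress grows at rate at most $2/\sigma(J)$.

When $J$ has progress $y$, it contributes $w(J)(x_i-y)$ to $F_i(t)$. Its contribution to the integral of $F_i(t)$ over the times at which $A_i$ is served is thus at least $w(J)\sigma(J)x_i^2/4$. The sum of $w(J)\sigma(J)$ over the jobs saturated in epoch $j$ is at least $(\sigma^{(j)})^2/2$. Lemmas \ref{lem:volume} and \ref{lem:served} now give
\[
\frac{x_i^2}8\sum_j(\sigma^{(j)})^2\le8Lx_i(\OPTph+\theta_iT_i)=O(L^2x_i\Gamma).
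\]
The final claim follows from $x_i\ge\Gamma/(2K_i^2)$.
\end{proof}

\begin{lem}\label{lem:overflow}
If $\kappa$ is a sufficiently large constant, then a phase that ends by (E1) has $\Gamma<\OPT$.
\end{lem}

\begin{proof}
Suppose that $\OPT\le\Gamma$, and that the phase ends because of a promotion into $A_i$. Let
\[
H=\kappa L^3K_i\qquad\text{and}\qquad\Delta=\kappa L^2K_i/2\le H/2 .
\]
At the start of the phase, $w(A_i)\le H-\Delta$. Indeed, the limit in the previous phase, if there was one, was either $H/2$ or $\kappa(L-1)^3K_i$.

A regular group weighs at most twice its saturated part. By Lemma \ref{lem:groups} for $A_{i-1}$, the weights $m_1,m_2,\dots$ of the regular groups sent to $A_i$ satisfy
\begin{equation}\label{eq:squares}
\sum_jm_j^2=O(L^2\Gamma/x_i),
\end{equation}
and each of them is $O(LK_i)$. An early group weighs at most $B_{i-1}\le2B_i\le2K_i$. All free groups together weigh at most $K_{i-1}=2K_i$. These bounds include the canceled group. The saturated weight in $A_i$ at the end of the phase is also $O(LK_i)$. For large $\kappa$, each of these weights is at most $\Delta/100$.

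Let $U$ be the set of unsaturated jobs in $A_i$ at the end of the phase. Then $w(U)\ge H-\Delta/50$. For $a=1,2,3$, let $t_a$ be the time of the first promotion after which the jobs of $U$ that have reached $A_i$ weigh at least $H-\Delta+a\Delta/4$. In each of the intervals $(t_1,t_2]$ and $(t_2,t_3]$, weight at least $\Delta/4-\Delta/100$ enters $A_i$.

Let $S$ consist of the jobs of $U$ that have reached $A_i$ by time $t_1$, so that $w(S)\ge H/2$. From $t_1$ to the end of the phase, $S$ receives at least half the processing given by $A_i$. The bin does not promote in this period, so it is passive for at most $2\tau_i$ on its clock. By Observation \ref{obs:slots}, during any $\rho\ge16$ complete slots after $t_1$, the set $S$ receives processing at least
\begin{equation}\label{eq:old}
\frac12\Bigl(\frac{\rho\tau_i}4-2\tau_i\Bigr)\ge\frac{\rho\tau_i}{16}.
\end{equation}

\textbf{Early groups bring little weight.} Write $d=d_i$, and number the slots between $t_1$ and $t_3$ by $1,\dots,z$. We show that only $O(dL)$ of them end with an early promotion. We may assume that $z>d$, and that $A_{i-1}$ is not trivial at $t_3$. For both values of $\gamma$ we then have $K_i^{\gamma-1}\le k$, by Observation \ref{obs:param}(d).

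By \eqref{eq:old} with $\rho=d$, the slots $1,\dots,z-d$ are confirmed. Let $Y_j$ be the total length of the first $j$ slots, as epochs of $A_{i-1}$. Then $Y_1\ge\tau_i/4$, while Corollary \ref{cor:confirmed} gives $Y_{z-d}\le\Pi_i\le\Gamma/\theta_i$. Therefore
\[
Y_{z-d}/Y_1\le8kK_i^{\gamma-1}\le8k^2 .
\]
Every epoch numbered between $j+d+1$ and $z$ has quota at least $Y_j/d$. If it ends with an early promotion, its length is at least its quota. Hence $Y$ has doubled once $2d$ early promotions have taken place after slot $j$. This leaves room for only $O(dL)$ early promotions in the first $z-d$ slots, and there are at most $d$ more in the others.

The early groups thus weigh $O(dLB_i)=O(L^2K_i)$ in total, which is at most $\Delta/100$ for large $\kappa$. It follows that in each of $(t_1,t_2]$ and $(t_2,t_3]$, regular groups bring weight at least $\Delta/5$.

\textbf{Regular groups cannot bring this much.} The regular groups of $(t_1,t_2]$ contain saturated weight at least $\Delta/10$. Their epochs lie within $[t_1,t_2]$. So $A_{i-1}$ is served during $[t_1,t_2]$ for time at least $\Delta x_{i-1}/10\ge\Delta x_i/80$.

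Let $\rho$ be the number of slots between $t_2$ and $t_3$. By \eqref{eq:squares} and the Cauchy--Schwarz inequality,
\[
\rho=\Omega\Bigl(\frac{\Delta^2x_i}{L^2\Gamma}\Bigr).
\]
This is $\Omega(\kappa^2)$, so $\rho\ge16$ for large $\kappa$. By \eqref{eq:old}, we have $F_i(t)\ge\rho\tau_i/16$ throughout $(t_1,t_2)$. Integrate Lemma \ref{lem:volume} over the times in this interval at which $A_{i-1}$ is served. Using Lemma \ref{lem:served}, we get
\[
\frac{\Delta x_i}{80}\cdot\frac{\rho\tau_i}{16}\le8Lx_i(\OPTph+\theta_iT_{i-1})=O(L^2x_i\Gamma).
\]
Substituting the bound on $\rho$ gives $\Delta^3x_i\tau_i=O(L^4\Gamma^2)$. But Observation \ref{obs:param}(b) gives $\Delta^3x_i\tau_i\ge\kappa^3L^6\Gamma^2/32$. This is a contradiction for large $\kappa$.
\end{proof}

With $\kappa$ fixed, it remains to add up the costs.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Consider one phase. While $A_i$ is served, the bins of index at least $i$ hold weight at most $2\kappa L^3K_i$, by (E1). Every other alive job is in a passive bin whose clock runs. The same holds for all alive jobs when the machine is idle. By Observation \ref{obs:slots}, a job spends at most $2\tau_\ell$ such time in $A_\ell$. Lemmas \ref{lem:delay} and \ref{lem:served} therefore bound the cost of the phase by
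\[
2\kappa L^3k\sum_i\theta_iT_i+2\sum_i\tau_iM_i=O(L^3k\cdot\OPTph+L^4k\Gamma).
\]
This does not depend on where the last phase was cut off.

Initially $\Gamma=w(J_1)\le\OPT$. By Observation \ref{obs:basic} and Lemma \ref{lem:overflow}, $q$ is incremented only when $\Gamma\le\OPT$. So $\Gamma\le16\,\OPT$ at all times. Similarly, $k\le2n^{1/(1+\gamma)}$ by (E3). The product $k\Gamma$ at least doubles from each phase to the next, and the values $\OPTph$ add up to at most $\OPT$. The total cost is thus $O(L^4k)\cdot\OPT$, for the final values of $L$ and $k$. Finally, $1/(1+\gamma)$ equals $1/2$ for $\gamma=1$ and $\sqrt2-1$ for $\gamma=\sqrt2$.
\end{proof}

\section{The Lower Bound Construction}

Fix a deterministic non-clairvoyant algorithm, and integers $a,z\ge2$.

\begin{defn}
Let $\Lambda_0=0$, and for $j\ge1$ let
\[
m_j=\max(1,\lfloor\Lambda_{j-1}/a\rfloor),\qquad\Lambda_j=\Lambda_{j-1}+m_j .
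\]
Let $R$ be the first index with $\Lambda_R\ge z$, and write $\Lambda=\Lambda_R$. In the \emph{unweighted} construction, \emph{batch} $j$ consists of $m_j$ jobs of weight $1$. In the \emph{weighted} construction, it is a single job of weight $m_j$.
\end{defn}

\begin{obs}\label{obs:batches}
We have $z\le\Lambda\le2z$ and $R=O(a\log z)$. Every $j$ satisfies $\Lambda_j\le3am_j$, and $\Lambda_j\ge am_j$ whenever $m_j>1$.
\end{obs}

From now on we measure time in units of $\Lambda$, so processing times of at least $1/\Lambda$ are allowed. The construction has two parts.

\textbf{Rounds.} Let $t_0=0$. For $j=1,\dots,R$, round $j$ starts at time $t_{j-1}$ with the release of batch $j$. No job completes during the rounds. Round $j$ ends at the first time $t_j$ at which one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item during this round, the machine has spent one unit of time on earlier batches or idle;
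\item a job of weight $1$ in batch $j$ has received one unit of processing.
\end{enumerate}
After round $R$, we set $p(J)=e_{t_R}(J)+w(J)/\Lambda$ for every job in the batches. Since the algorithm is deterministic and non-clairvoyant, these values are consistent with its run so far.

\textbf{Stream.} Let $C=8a\Lambda$. Starting at time $t_R$, we release $C\Lambda$ jobs at intervals of $1/\Lambda$. Each has weight $1$ and processing time $1/\Lambda$.

\section{Analysis of the Lower Bound Construction}

Let $f(n)$ be the worst ratio of the algorithm on instances with at most $n$ jobs. For the unweighted construction, only instances with unit weights are counted in $f$.

\begin{thm}\label{thm:lower}
Every deterministic non-clairvoyant algorithm satisfies the following.
\begin{enumerate}
\item With unit weights, $f(n)>\frac1{20}\,n^{\sqrt2-1}$ for infinitely many $n$.
\item With arbitrary weights, $f(n)>\frac1{40}\sqrt{n/\log n}$ for infinitely many $n$.
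\end{enumerate}
\end{thm}

Let $n_0$ be the number of jobs in the batches. It is $\Lambda$ in the unweighted construction and $R$ in the weighted one. Lemma \ref{lem:rounds} shows that a good ratio on $n_0$ jobs makes the rounds cheap for the optimum. Lemma \ref{lem:stream} shows that the stream then forces a bad ratio.

\begin{lem}\label{lem:rounds}
If $a\ge2f(n_0)$, then all rounds end and $t_R\le5a\Lambda$. Moreover, processing the batches in order of release costs at most $C$.
\end{lem}

\begin{proof}
Stop the construction at any time $t$ in, or at the end of, some round $R'\le R$. Set $p(J)=e_t(J)+w(J)/\Lambda$ for the jobs released so far. This is an instance with at most $n_0$ jobs, on which the algorithm behaves in the same way until $t$. Treat $t$ as the end $t_{R'}$ of round $R'$, and let
\[
X=\sum_{j\le R'}m_j(t_j-t_{j-1})\ge t .
\]

Consider the schedule that processes the jobs in order of release. For $h\le j$, the batches $h,\dots,j$ have total processing time at most $(t_j-t_{h-1})+(R'-j)+1$. The first term bounds what the algorithm gives them by time $t_j$, the second what it gives them in later rounds, and the third the added amounts $w(J)/\Lambda$. Apply this to the batch $h$ that starts the busy period containing batch $j$. It shows that the schedule completes batch $j$ by time $t_j+R'-j+1$. Its cost is therefore at most
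\[
X+\sum_{j\le R'}m_j(R'-j+1)=X+\sum_{j\le R'}\Lambda_j\le X+3a\Lambda .
\]

The algorithm holds weight $\Lambda_j$ during round $j$. A round with $m_j=1$ takes time at most $2$, so such rounds contribute at most $2\Lambda$ to $X$. By Observation \ref{obs:batches}, the algorithm pays at least $a(X-2\Lambda)$. As its ratio on this instance is at most $a/2$,
\[
a(X-2\Lambda)\le\frac a2\,(X+3a\Lambda).
\]
Thus $t\le X\le(3a+4)\Lambda\le5a\Lambda$ wherever we stop, so all rounds end. Taking $t=t_R$ gives the bound of $8a\Lambda=C$ on the cost.
\end{proof}

\begin{lem}\label{lem:stream}
If $a\ge2f(n_0)$, then $f(36az^2)\ge z/5$.
\end{lem}

\begin{proof}
The instance has at most $\Lambda+C\Lambda\le9a\Lambda^2\le36az^2$ jobs.

At time $t_R$, the batches have total remaining processing time $1$ in the algorithm. The stream supplies work as fast as the machine can process it. Hence the total remaining processing time is at least $1$ throughout $[t_R,t_R+C]$. An alive job $J$ accounts for at most $w(J)/\Lambda$ of it. So $W(t)\ge\Lambda$ on this interval, and the algorithm pays at least $C\Lambda$.

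To bound the optimum, consider the last round that ended by condition (ii), and call a job that caused it to end \emph{special}. If there is no such round, no job is special. We claim that for every $h$, the non-special jobs of batches $h,\dots,R$ have total processing time at most $t_R-t_{h-1}$.

It is enough to find one unit of time in $[t_{h-1},t_R]$ that the algorithm did not spend on these jobs, since the added amounts sum to at most $1$. If the special job belongs to one of these batches, the processing it received provides this unit. Otherwise round $h$ ended by condition (i), which provides it. This proves the claim.

By the claim, processing the non-special jobs in order of release completes them all by time $t_R$. By Lemma \ref{lem:rounds}, this costs at most $C$. We then process each stream job upon release, at total cost $C$. The special job is processed last. It has weight $1$ and processing time at most $t_R+1$, so it costs at most $2t_R+C+1\le3C$. Hence $\OPT\le5C$, and the ratio is at least $\Lambda/5\ge z/5$.
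\end{proof}

The two lower bounds differ only in the choice of $a$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
\textbf{Unit weights.} Let $\alpha=\sqrt2-1$, so that $\alpha(2+\alpha)=1$, and let $c=1/20$. Suppose that $f(n)\le cn^\alpha$ for all large $n$. For large $z$, take $a=\lceil2c(2z)^\alpha\rceil\le4cz^\alpha$. Since $n_0\le2z$, Lemma \ref{lem:stream} applies and gives
\[
\frac z5\le c\,\bigl(144c\,z^{2+\alpha}\bigr)^\alpha=c\,(144c)^\alpha z<\frac{3z}{20},
\]
a contradiction.

\textbf{Arbitrary weights.} Let $c=1/40$, and suppose that $f(n)\le c\sqrt{n/\log n}$ for all large $n$. Take $a=\lceil\log z\rceil$. Then $n_0=R=O(\log^2z)$, so $f(n_0)=o(\log z)$. For large $z$, Lemma \ref{lem:stream} applies and gives
\[
\frac z5\le c\sqrt{\frac{36az^2}{2\log z}}\le6cz=\frac{3z}{20},
\]
which is again a contradiction.
\end{proof}

\end{document}
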